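\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\usepackage{xy} \xyoption{all}

\newcommand{\andSep}{\quad\text{and}\quad}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\JS}{\mathcal{Z}}
\newcommand{\HF}{\mathcal{R}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\tp}{\mathrm{top}}
\newcommand{\Ab}{\overline{A}}
\newcommand{\ca}{$C^*$-algebra}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Perf}{Perf}

\newtheorem{lma}{Lemma}[section]
\newtheorem{thm}[lma]{Theorem}
\newtheorem{cor}[lma]{Corollary}
\newtheorem{prp}[lma]{Proposition}
\newtheorem{thmIntro}{Theorem}
\renewcommand{\thethmIntro}{\Alph{thmIntro}}
\newtheorem{corIntro}[thmIntro]{Corollary}

\theoremstyle{definition}
\newtheorem{dfn}[lma]{Definition}
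\newtheorem{rmk}[lma]{Remark}
\newtheorem{rmks}[lma]{Remarks}
\newtheorem{exas}[lma]{Examples}
\newtheorem{pgr}[lma]{}

\title[Algebraic K-theory of finite C*-algebras]{Dense semiprime ideals and the algebraic K-theory of finite C*-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 46L80, 19D50. Secondary 46L05, 46L10, 16N60, 19D55}

\begin{document}

\begin{abstract}
We show that the difference between the algebraic and the topological K-theory of a unital \ca{} depends only on its uniform tracial completion.
We assume a weak comparison property, which holds for all exact $\JS$-stable algebras.
This extends Karoubi's conjecture to \ca{s} with traces.
For example, it expresses all higher algebraic K-groups of UHF algebras, irrational rotation algebras and the Jiang--Su algebra in terms of those of the hyperfinite $\mathrm{II}_1$ factor.
There are analogous results for Hochschild and cyclic homology.

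All of this follows from one isomorphism of rings.
The quotient of the stabilization by its dense semiprime ideal of finite-rank elements does not change under tracial completion.
\end{abstract}

\maketitle

%==========================================================================================
\section{Introduction}

A \ca{} $A$ has algebraic K-groups $K_n(A)$, which see only the underlying ring, and topological K-groups $K_n^\tp(A)$.
They are related by comparison maps
\[
c_n\colon K_n(A)\to K_n^\tp(A), \qquad n\in\ZZ,
\]
and a basic problem about \ca{s} as rings is to describe how far these maps are from being isomorphisms; see \cite{Ros97, Ros05}.
Karoubi conjectured that they are isomorphisms if $A$ is stable.
He proved this for $n\leq0$ \cite{Kar79}, Higson treated $n=2$ \cite{Hig88}, and Suslin--Wodzicki settled all degrees \cite{SW92}.
Corti\~nas--Phillips extended the result to properly infinite algebras \cite{CP14}.
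As soon as $A$ has a tracial state, $c_2$ fails to be surjective.
In this paper we identify what takes the place of Karoubi's conjecture in the presence of traces.

Let $A$ be unital, and let $T(A)$ be its set of tracial states.
The \emph{uniform tracial completion} $\Ab$ arises by completing the unit ball of $A$ in the seminorm $\sup_{\tau\in T(A)}\tau(x^*x)^{1/2}$.
If $T(A)=\{\tau\}$, then $\Ab$ is the factor $\pi_\tau(A)''$, and if $T(A)$ is empty, then $\Ab=0$.

We say that $A$ has \emph{bounded comparison} if every positive element $a$ in $A\otimes\KK$ with $\sup_{\tau\in T(A)}d_\tau(a)<\infty$ is Cuntz below the unit of some matrix algebra over~$A$.
This holds for exact algebras with finite radius of comparison, in particular for exact $\JS$-stable algebras, and for the reduced \ca{s} of free groups;
see Examples~\ref{exa:Comparison}.

Our main result requires neither simplicity nor nuclearity.

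\begin{thmIntro}[See Corollary~\ref{prp:MayerVietoris}]
\label{MainThm}
Let $A$ be a unital \ca{} with bounded comparison.
Then the square of nonconnective K-theory spectra
\[
\xymatrix@R-8pt{
\bK(A) \ar[r] \ar[d] & \bK(\Ab) \ar[d] \\
\bK^\tp(A) \ar[r] & \bK^\tp(\Ab)
}
\]
is a homotopy pullback.
Thus there is an exact sequence, indexed by $n\in\ZZ$,
\[
\cdots\to K_{n+1}^\tp(\Ab)\to K_n(A)\to K_n(\Ab)\oplus K_n^\tp(A)\to K_n^\tp(\Ab)\to\cdots.
\]
\end{thmIntro}

For traceless algebras, the right column vanishes and we recover the isomorphism $K_*(A)\cong K_*^\tp(A)$.
In the opposite case of a unique trace, the sequence can be solved.

\begin{corIntro}[See Theorem~\ref{prp:Formula}]
\label{corB}
Let $A$ be a unital \ca{} with bounded comparison and a unique tracial state $\tau$, and assume that $M:=\pi_\tau(A)''$ is infinite-dimensional.
Then, for every $n\geq1$, we have
\[
K_n(A)\cong
\begin{cases}
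K_n(M)\oplus\ker\big(\tau_*\colon K_0(A)\to\RR\big), & \text{$n$ even},\\
K_n(M)\oplus K_1^\tp(A)\oplus\RR/\tau_*(K_0(A)), & \text{$n$ odd}.
\end{cases}
\]
The same formulas hold for $n=-2$ and $n=-3$, and we have $K_{-2}(M)=0$.
\end{corIntro}

For instance, in every even degree $n\geq2$, the CAR algebra, the Jiang--Su algebra, the irrational rotation algebras and the hyperfinite $\mathrm{II}_1$ factor $\HF$ all have the same algebraic K-group.

The case $n=1$ of Corollary~\ref{corB} has a long history.
It amounts to the description of $K_1(A)$ by determinants, which de la Harpe--Skandalis obtained for simple AF algebras \cite{HS84}, following work of Fack--de la Harpe on finite factors \cite{FH80}.
In other degrees, much is known for commutative algebras, notably through the work of Corti\~nas--Thom \cite{CT12}, and Aoki proved that $K_{-1}$ is homotopy invariant for all Banach rings \cite{Aok24}.
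We know of no earlier description of $K_n(A)$, for any $n\geq2$, for an infinite-dimensional, simple, unital \ca{} with a trace.
We stress that our description is relative: we do not compute $K_n(M)$ for $n\geq2$ or $n\leq-3$.

\medskip

The proof is about ideals that are not closed.
Gardella--Kitamura--Thiel \cite{GKT23} showed that an ideal in a \ca{} is semiprime exactly when it is idempotent, and that such ideals admit roots and polar decomposition much as closed ideals do.
Their quotients can nevertheless be very unlike \ca{s}.
A recent illustration is the dense maximal ideal constructed by Liu--Ma \cite{LM26}.

The simplest dense semiprime ideal in $A\otimes\KK$ is the ideal $F(A)$ that is algebraically generated by the corner $A\otimes e_{11}$.
We consider the ring
\[
R(A):=(A\otimes\KK)/F(A).
\]
For $A=\CC$, this is the ring of compact operators modulo finite-rank operators.
The K-theory of $R(A)$ is the cofibre of the comparison map, so Theorem~\ref{MainThm} is a consequence of the next result.

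\begin{thmIntro}[See Theorem~\ref{prp:RingIso}]
\label{thmC}
Let $A$ be a unital \ca{} with bounded comparison.
Then the canonical map $R(A)\to R(\Ab)$ is an isomorphism of rings.
\end{thmIntro}

Since this is a statement about rings, it applies to every localizing invariant.

\begin{corIntro}[See Corollary~\ref{prp:Cyclic}]
Let $A$ be a unital \ca{} with bounded comparison.
Then $A\to\Ab$ induces isomorphisms on algebraic Hochschild homology, on algebraic cyclic homology, and on all of Bass' groups $N^pK_n$ for $p\geq1$.
\end{corIntro}

Together with the classification of amenable tracially complete \ca{s} \cite{CCE23}, we also obtain:

\begin{corIntro}[See Corollary~\ref{prp:Nuclear}]
For a unital, separable, nuclear, $\JS$-stable \ca{} $A$, the ring $R(A)$ depends only on the simplex $T(A)$.
The same is therefore true of the fibre of $\bK(A)\to\bK^\tp(A)$ and of the algebraic cyclic homology of $A$.
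\end{corIntro}

The tracial completion was introduced by Ozawa \cite{Oza13}.
The principle that what traces do not see behaves like a stable algebra is central to the abstract approach to classification \cite{CGS23}, and Theorem~\ref{thmC} can be read as a ring-theoretic form of it.
Our argument adapts Sait\^o's noncommutative Lusin theorem \cite{Sai67}.
For the passage to K-theory we use flatness arguments in the style of Wodzicki \cite{Wod90}, and a delooping by finite-rank operators as in \cite{Aok24}.

\medskip

The paper is organized as follows.
In Section~\ref{sec:Ideals} we compare the algebraic and the tracial notion of finite rank.
In Section~\ref{sec:Lusin} we prove Theorem~\ref{thmC}.
In Section~\ref{sec:Localizing} we deduce Theorem~\ref{MainThm} and its analogs for other invariants.
Section~\ref{sec:Computations} contains the explicit computations.

\subsection*{Conventions}

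Ideals are two-sided and need not be closed.
We write $\KK$ for the compact operators on $\ell^2$, with matrix units $e_{ij}$ for $i,j\geq1$.
For a unital \ca{} $A$ we set $e_n:=1\otimes(e_{11}+\ldots+e_{nn})$, and we identify $M_n(A)$ with $e_n(A\otimes\KK)e_n$.
For positive elements, $a\precsim b$ means that $a$ is a norm limit of elements of the form $s^*bs$.
Groups $K_n$ without a superscript are algebraic.

%==========================================================================================
\section{Ideals of finite-rank elements}
\label{sec:Ideals}

In this section we consider two dense semiprime ideals in $A\otimes\KK$, one defined algebraically and one defined by traces.
We show that they agree exactly when $A$ has bounded comparison;
see Corollary~\ref{prp:IdealsAgree}.

\begin{pgr}
\label{pgr:Rank}
Let $A$ be a unital \ca.
Given $\tau\in T(A)$, set $M_\tau:=\pi_\tau(A)''$.
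For $x\in A\otimes\KK$, let $d_\tau(x)$ be the value of $\tau\otimes\Tr$ on the right support projection of the image of $x$ in $M_\tau\bar\otimes B(\ell^2)$.
We put
\[
\rk(x):=\sup_{\tau\in T(A)}d_\tau(x)\in[0,\infty],
\]
with $\rk(x):=0$ if $T(A)$ is empty.
Standard properties of support projections give
\[
\rk(x)=\rk(x^*)=\rk(|x|^s), \qquad
\rk(xy)\leq\min\{\rk(x),\rk(y)\}
\]
for $s>0$.
They also give $\rk(\sum_jx_j)\leq\sum_j\rk(x_j)$ for every norm-convergent series.

Let $F(A)$ be the ideal of $A\otimes\KK$ that is algebraically generated by $e_1$, and set
\[
F_T(A):=\big\{x\in A\otimes\KK:\rk(x)<\infty\big\}, \andSep
R(A):=(A\otimes\KK)/F(A).
\]
Then $F_T(A)$ is an ideal, and $e_n\in F(A)\subseteq F_T(A)$ for all $n$.
\end{pgr}

\begin{lma}
\label{prp:Semiprime}
Let $A$ be a unital \ca.
Then $F(A)$ and $F_T(A)$ are dense semiprime ideals.
For $x\in A\otimes\KK$, the conditions $x\in F(A)$, $x^*x\in F(A)$ and $xx^*\in F(A)$ are equivalent.
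\end{lma}
\begin{proof}
Both ideals contain every $e_n$ and are therefore dense.
The ideal $F(A)$ is idempotent, since $ye_1z=(ye_1)(e_1z)$.
The ideal $F_T(A)$ is closed under roots of positive elements.
By \cite[Theorem~A]{GKT23}, both are semiprime, and $F(A)$ is closed under roots of positive elements as well.
By polar decomposition, we have $x=y(x^*x)^{1/4}=(xx^*)^{1/4}z$ for suitable $y,z\in A\otimes\KK$.
The last statement follows.
\end{proof}

Cuntz subequivalence is an approximate relation, while membership in $F(A)$ asks for an exact factorization.
The next result passes from one to the other at the cost of doubling the matrix size.
The proof is an intertwining argument like the one in \cite{CEI08}, with a unitary dilation in place of stable rank one.

\begin{prp}
\label{prp:Doubling}
Let $A$ be a unital \ca, and let $a\in(A\otimes\KK)_+$.
Then the following are equivalent:
\begin{enumerate}
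\item $a\in F(A)$.
\item $a\precsim e_n$ for some $n$.
\item $a=t^*t$ for some $m$ and some $t\in e_m(A\otimes\KK)$.
\end{enumerate}
\end{prp}
\begin{proof}
It is clear that~(3) implies~(1).

\emph{We show that~(1) implies~(2).}
If $a=\sum_{i=1}^ny_ie_1z_i$, then $a=ye_nz$ for $y:=\sum_iy_i(1\otimes e_{1i})$ and $z:=\sum_i(1\otimes e_{i1})z_i$.
Hence $a^2\leq\|y\|^2z^*e_nz$, and so $a\precsim e_n$.

\emph{We show that~(2) implies~(3).}
Choose continuous functions $f_k\colon[0,\infty)\to[0,1]$ that vanish near $0$, are equal to $1$ on $[\frac1k,\infty)$, and satisfy $f_{k+1}f_k=f_k$.
Set $a_k:=f_k(a)$.
We have $a_k=(a_k+a_{k+1}-1)_+$ and $a_k+a_{k+1}\precsim a\precsim e_n$.
By \cite[Lemma~2.2]{KR02}, each $a_k$ is therefore of the form $s^*e_ns$.
Thus there are contractions $v_k\in e_n(A\otimes\KK)$ with
\[
v_k^*v_k=a_{k+1}.
\]

The contraction $z_k:=v_kv_{k+1}^*\in M_n(A)$ satisfies
\[
z_kv_{k+1}a_k=v_ka_{k+2}a_k=v_ka_k.
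\]
Both $v_{k+1}a_k$ and $v_ka_k$ have absolute value $a_k$.
It follows that $(e_n-z_k^*z_k)^{1/2}$ annihilates $v_{k+1}a_k$.
Consequently, the unitary
\[
u_k:=\begin{pmatrix} z_k & (e_n-z_kz_k^*)^{1/2}\\ (e_n-z_k^*z_k)^{1/2} & -z_k^*\end{pmatrix}\in M_{2n}(A)
\]
satisfies $u_kv_{k+1}a_k=v_ka_k$.

Set $w_k:=u_1\cdots u_{k-1}v_k\in e_{2n}(A\otimes\KK)$.
Then $w_k^*w_k=a_{k+1}$ and $w_{k+1}a_k=w_ka_k$.
Since $a_la_k=a_k$ for $l>k$, we get $w_la_k=w_ka_k$ for all $l\geq k$.
The $w_l$ are contractions and $a_ka^{1/2}\to a^{1/2}$, so the sequence $(w_la^{1/2})_l$ converges in norm to some $t\in e_{2n}(A\otimes\KK)$.
Finally, $t^*t=\lim_la^{1/2}a_{l+1}a^{1/2}=a$.
\end{proof}

\begin{dfn}
A unital \ca{} $A$ has \emph{bounded comparison} if for every $a\in(A\otimes\KK)_+$ with $\rk(a)<\infty$ there is $n$ such that $a\precsim e_n$.
\end{dfn}

Combining Lemma~\ref{prp:Semiprime} with Proposition~\ref{prp:Doubling}, we obtain:

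\begin{cor}
\label{prp:IdealsAgree}
A unital \ca{} $A$ has bounded comparison if and only if $F(A)=F_T(A)$.
\end{cor}

\begin{exas}
\label{exa:Comparison}
Assume that there is $r\geq0$ such that $a\precsim e_n$ whenever $a$ is a positive matrix over $A$ with $\rk(a)+r<n$.
Then $A$ has bounded comparison.
Indeed, a positive element $a\in A\otimes\KK$ is the limit of the matrices $e_kae_k$, which have rank at most $\rk(a)$, and the set of elements Cuntz below $e_n$ is closed.
This covers the following cases.

(1) Unital algebras with strict comparison with respect to traces, such as $C^*_r(\mathbb{F}_m)$ for $m\geq2$; see \cite{AGKP25}.

(2) Unital, exact algebras with finite radius of comparison \cite{BRT12}, since quasitraces on exact \ca{s} are traces \cite{Haa14}.
This includes all unital, exact, $\JS$-stable algebras \cite{Ror04}.

(3) Unital, properly infinite algebras, where $a\precsim e_1$ for every positive matrix $a$.
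\end{exas}

%==========================================================================================
\section{Tracial completion modulo finite rank}
\label{sec:Lusin}

In this section we prove Theorem~\ref{thmC}.
The idea is that an element of small $2$-norm is the sum of an element of small norm and an element of small rank.
Terms of small norm can be summed in $A\otimes\KK$, and terms of small rank can be summed in the ideal of finite-rank elements.

\begin{pgr}
\label{pgr:Completion}
Let $A$ be a unital \ca.
For a matrix $x$ over $A$, set
\[
\|x\|_2:=\sup_{\tau\in T(A)}(\tau\otimes\Tr)(x^*x)^{1/2}.
\]
The \emph{uniform tracial completion} $\Ab$ is the \ca{} of norm-bounded $\|\cdot\|_2$-Cauchy sequences in $A$, modulo the closed ideal of $\|\cdot\|_2$-null sequences;
see \cite{Oza13, CCE23}.
We write $\iota\colon A\to\Ab$ for the canonical map, which need not be injective, and we use the same letter for $\iota\otimes\mathrm{id}_\KK$.

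For $\tau\in T(A)$, the trace $\tau$ and the map $\pi_\tau\colon A\to M_\tau$ extend to $\Ab$ by continuity.
We use these extensions to define $\|\cdot\|_2$, $\rk$ and $F_T(\Ab)$ for $\Ab$.
In particular, $\rk(\iota(x))=\rk(x)$ for all $x\in A\otimes\KK$.

For each fixed $k$, the following facts are immediate from the definition.
\begin{itemize}
\item $\|\cdot\|_2$ is a norm on $M_k(\Ab)$. Multiplication and involution are $\|\cdot\|_2$-continuous on norm-bounded sets.
\item A $\|\cdot\|_2$-Cauchy sequence of contractions in $M_k(A)$ converges to a contraction in $M_k(\Ab)$.
\item Every contraction in $M_k(\Ab)$ is such a limit, since contractions lift along quotient maps.
\end{itemize}
If $A$ has only finitely many extremal tracial states $\tau_1,\ldots,\tau_r$, then Kaplansky's density theorem gives $\Ab=M_{\tau_1}\oplus\ldots\oplus M_{\tau_r}$.
\end{pgr}

The next result is a version of Lusin's theorem that is uniform in the traces;
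compare \cite{Sai67}.

\begin{lma}
\label{prp:Lusin}
Let $A$ be a unital \ca, let $x\in M_k(\Ab)$, and let $\varepsilon>0$.
Then there exist $a\in M_k(A)$, a positive contraction $b\in M_k(A)$, and a sequence $(y_m)_m$ in the norm-closed left ideal of $M_k(A)$ generated by $b$, such that
\[
\|a\|\leq2\|x\|, \qquad \rk(b)\leq\varepsilon, \qquad \sup_m\|y_m\|\leq3\|x\|,
\]
and such that $\iota(y_m)$ converges to $x-\iota(a)$ in $\|\cdot\|_2$.
\end{lma}
\begin{proof}
We may assume that $\|x\|=1$.
Choose contractions $x_1,x_2,\ldots$ in $M_k(A)$ converging to $x$ so fast that $u_m:=x_{m+1}-x_m$ satisfies $\|u_m\|_2^2\leq8^{-m}\varepsilon/4$.
Let $g_m\colon[0,\infty)\to[0,1]$ be continuous, equal to $0$ on $[0,2^{-m-1}]$, and equal to $1$ on $[2^{-m},\infty)$.
Set
\[
u_m'':=u_mg_m(|u_m|), \andSep u_m':=u_m-u_m''.
\]
Then $\|u_m'\|\leq2^{-m}$, and Chebyshev's inequality gives
\[
\rk(u_m'')\leq4^{m+1}\|u_m\|_2^2\leq2^{-m}\varepsilon.
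\]

Define
\[
a:=x_1+\sum_{m=1}^\infty u_m', \qquad
b:=\frac14\sum_{m=1}^\infty2^{-m}(u_m'')^*u_m'', \qquad
y_m:=\sum_{i=1}^{m-1}u_i''.
\]
Then $\|a\|\leq2$, $\|b\|\leq1$ and $\rk(b)\leq\varepsilon$.
Each $(u_i'')^*u_i''$ is dominated by a multiple of $b$, so each $y_m$ lies in the closed left ideal generated by $b$.
The identity
\[
y_m=x_m-x_1-\sum_{i=1}^{m-1}u_i'
\]
shows that $\|y_m\|\leq3$ and that $\iota(y_m)$ converges to $x-\iota(a)$ in $\|\cdot\|_2$.
\end{proof}

\begin{thm}
\label{prp:RingIso}
Let $A$ be a unital \ca.
Then:
\begin{enumerate}
\item The map $\iota$ induces an isomorphism $(A\otimes\KK)/F_T(A)\to(\Ab\otimes\KK)/F_T(\Ab)$.
\item If $A$ has bounded comparison, then $\iota$ induces an isomorphism $R(A)\to R(\Ab)$.
\end{enumerate}
\end{thm}
\begin{proof}
Since $\iota$ preserves ranks, the map in~(1) is well defined and injective.
The map in~(2) is well defined since $\iota(e_1)=e_1$.
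If $\iota(x)\in F(\Ab)$, then $\rk(x)<\infty$, and so $x\in F(A)$ by Corollary~\ref{prp:IdealsAgree}.
Thus the map in~(2) is injective as well.

To prove surjectivity, let $x\in\Ab\otimes\KK$.
Write $x=\sum_{j=1}^\infty x_j$ with $x_j\in M_{k_j}(\Ab)$ and $\sum_j\|x_j\|<\infty$.
Applying Lemma~\ref{prp:Lusin} to $x_j$ and $2^{-j}$, we obtain $a_j$, $b_j$ and $(y_{j,m})_m$ in $M_{k_j}(A)$.
Set $y_j:=x_j-\iota(a_j)$.
The series
\[
a:=\sum_ja_j, \qquad b:=\sum_j2^{-j}b_j, \qquad y:=\sum_jy_j
\]
converge in norm.
We have $a,b\in A\otimes\KK$, $\rk(b)\leq1$, and
\[
x=\iota(a)+y.
\]
It remains to show that $y$ belongs to the relevant ideal.

\medskip

\textbf{Claim 1:}
\emph{We have $y\in F_T(\Ab)$.}
For $\tau\in T(A)$, the operator $\pi_\tau(y_j)$ is the strong limit of the bounded sequence $(\pi_\tau(y_{j,m}))_m$.
Its right support therefore lies under the support of $\pi_\tau(b_j)$.
Hence $\rk(y_j)\leq2^{-j}$ and $\rk(y)\leq1$.
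This proves the claim, and with it~(1).

\medskip

\textbf{Claim 2:}
\emph{If $A$ has bounded comparison, then $y\in F(\Ab)$.}
By Proposition~\ref{prp:Doubling}, we have $b=t^*t$ for some $n$ and some $t\in e_n(A\otimes\KK)$.
Let $t=wb^{1/2}$ be the polar decomposition in $(A\otimes\KK)^{**}$, and let $L$ be the closed left ideal of $A\otimes\KK$ generated by $b$.
For $c\in A\otimes\KK$ we have $cb^{1/2}w^*=ct^*$.
It follows that
\begin{equation}
\label{eq:Transport}
vw^*\in(A\otimes\KK)e_n, \andSep (vw^*)(v'w^*)^*=vv'^*
\end{equation}
for all $v,v'\in L$.

All the elements $y_{j,m}$ belong to $L$.
Set
\[
z_{j,m}:=y_{j,m}w^*\in e_{k_j}(A\otimes\KK)e_n.
\]
For fixed $j$, these are matrices over $A$ of a fixed size, with norm at most $3\|x_j\|$.
By~\eqref{eq:Transport} and the trace property,
\[
\|z_{j,m}-z_{j,l}\|_2=\|y_{j,m}-y_{j,l}\|_2.
\]
Hence $(z_{j,m})_m$ converges in $\|\cdot\|_2$ to some $z_j\in e_{k_j}(\Ab\otimes\KK)e_n$ with $\|z_j\|\leq3\|x_j\|$.
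Passing to the limit in the identity $z_{i,m}z_{j,m}^*=y_{i,m}y_{j,m}^*$, we get $z_iz_j^*=y_iy_j^*$ for all~$i$ and~$j$.

The series $z:=\sum_jz_j$ converges in norm, and it satisfies $z=ze_n$.
Therefore
\[
yy^*=zz^*=ze_nz^*\in F(\Ab).
\]
Lemma~\ref{prp:Semiprime}, applied to $\Ab$, now gives $y\in F(\Ab)$.
This proves the claim and~(2).
\end{proof}

%==========================================================================================
\section{Localizing invariants}
\label{sec:Localizing}

In this section we show that $R(A)$ measures the effect of stabilization on any localizing invariant.
We then derive Theorem~\ref{MainThm} from Theorem~\ref{prp:RingIso}.

\begin{pgr}
By a \emph{localizing invariant} we mean a functor $E$ from small stable $\CC$-linear $\infty$-categories to spectra that inverts idempotent completion and sends Verdier quotient sequences to fibre sequences.
Compare \cite{BGT13}; we do not ask $E$ to preserve filtered colimits.
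Examples are nonconnective K-theory $\bK$, and Hochschild and cyclic homology over $\QQ$ or $\CC$.

For a unital $\CC$-algebra $S$ we write $E(S):=E(\Perf(S))$.
For a non-unital $\CC$-algebra~$J$ with unitization $J^+=J\oplus\CC$, we let $E(J)$ be the fibre of $E(J^+)\to E(\CC)$.
For \ca{s} and the examples above, this agrees with the usual definitions, by the excision theorems in \cite[Corollary~10.4]{SW92} and \cite{Wod90}.
\end{pgr}

\begin{prp}
\label{prp:Localization}
Let $U$ be a unital \ca, let $e\in U$ be a projection, and let $UeU$ be the ideal algebraically generated by $e$.
Then $Ue$ is a flat right $eUe$-module, and multiplication $Ue\otimes_{eUe}eU\to UeU$ is bijective.
Consequently, for every localizing invariant $E$ there is a fibre sequence
\[
E(eUe)\to E(U)\to E(U/UeU),
\]
which is natural in the pair $(U,e)$.
\end{prp}
\begin{proof}
Let $X=(x_1,\ldots,x_r)$ be a row with entries in $Ue$, and set
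\[
c:=(X^*X)^{1/4}\in M_r(eUe).
\]
By polar decomposition, $X=X'c$ for a row $X'=(x_1',\ldots,x_r')$ with entries in $Ue$.
Let $Y=(y_1,\ldots,y_r)^{\mathrm{t}}$ be a column with entries in $eU$ such that $XY=0$.
Then $Y^*c^4Y=0$, and two applications of the $C^*$-identity give $cY=0$.

For columns $Y$ with entries in $eUe$, this is the equational criterion for flatness of~$Ue$.
For general $Y$, it shows that
\[
\sum_ix_i\otimes y_i=\sum_jx_j'\otimes(cY)_j=0.
\]
Thus the multiplication map is injective, and it is clearly surjective.

It follows that the derived tensor product $Ue\otimes^{\mathbb{L}}_{eUe}eU$ is $UeU$, that is, $UeU$ is a stratifying ideal in the sense of \cite{CPS96}.
The thick subcategory of $\Perf(U)$ generated by $eU$ is $\Perf(eUe)$.
The Verdier quotient is generated by the image of $U$, whose endomorphism ring is the cofibre of $Ue\otimes^{\mathbb{L}}_{eUe}eU\to U$; see \cite{Nee92}.
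This cofibre is $U/UeU$.
Hence
\[
\Perf(eUe)\to\Perf(U)\to\Perf(U/UeU)
\]
is a Verdier quotient sequence up to idempotent completion.
Its functors are given by extension of scalars, so it is natural in $(U,e)$.
\end{proof}

\begin{thm}
\label{prp:Square}
Let $A$ be a unital \ca, and let $E$ be a localizing invariant.
Then the corner embedding gives a natural fibre sequence
\[
E(A)\to E(A\otimes\KK)\to E(R(A)).
\]
If $A$ has bounded comparison, then the following square is a homotopy pullback:
\[
\xymatrix@R-8pt{
E(A) \ar[r] \ar[d] & E(\Ab) \ar[d] \\
E(A\otimes\KK) \ar[r] & E(\Ab\otimes\KK).
}
\]
\end{thm}
\begin{proof}
Apply Proposition~\ref{prp:Localization} to $U=(A\otimes\KK)^+$ and $e=e_1$.
Here $eUe=A$, $UeU=F(A)$ and $U/UeU=R(A)^+$.
The second and third terms of the resulting sequence map compatibly to $E(\CC)$, and taking fibres gives the first statement.

Hence the cofibres of the vertical maps in the square are $E(R(A))$ and $E(R(\Ab))$.
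The induced map between them is an equivalence by Theorem~\ref{prp:RingIso}~(2).
\end{proof}

\begin{cor}
\label{prp:MayerVietoris}
Let $A$ be a unital \ca{} with bounded comparison.
Then $\bK(A)$ is the homotopy pullback of $\bK(\Ab)\to\bK^\tp(\Ab)\leftarrow\bK^\tp(A)$.
In particular, there is a natural exact sequence, indexed by $n\in\ZZ$,
\[
K_{n+1}^\tp(\Ab)\to K_n(A)\xrightarrow{(\iota_*,\,c_n)}K_n(\Ab)\oplus K_n^\tp(A)\xrightarrow{c_n-\iota_*}K_n^\tp(\Ab).
\]
\end{cor}
\begin{proof}
For every \ca{} $B$, the comparison map $\bK(B\otimes\KK)\to\bK^\tp(B\otimes\KK)$ is an equivalence, by \cite{Kar79} and \cite[Theorem~10.9]{SW92}.
So is the map $\bK^\tp(B)\to\bK^\tp(B\otimes\KK)$ induced by the corner embedding.
By naturality of the comparison map, these equivalences identify $\bK(B)\to\bK(B\otimes\KK)$ with $\bK(B)\to\bK^\tp(B)$.
Now apply Theorem~\ref{prp:Square} with $E=\bK$.
\end{proof}

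\begin{cor}
\label{prp:Cyclic}
Let $A$ be a unital \ca{} with bounded comparison, and let $k$ be $\QQ$ or $\CC$.
Then $\iota$ induces isomorphisms
\[
HH_n(A/k)\cong HH_n(\Ab/k), \quad
HC_n(A/k)\cong HC_n(\Ab/k), \quad
N^pK_n(A)\cong N^pK_n(\Ab)
\]
for all $n\in\ZZ$ and $p\geq1$.
\end{cor}
\begin{proof}
The algebraic Hochschild and cyclic homology of stable \ca{s} vanish \cite{Wod90}.
Stable \ca{s} are also K-regular, that is, all their groups $N^pK_n$ vanish \cite[Theorem~20]{Ros05}.
The spectrum $N^p\bK(S)$ is a natural direct summand of $\bK(S[t_1,\ldots,t_p])$, and it defines a localizing invariant.
In each case, the bottom row of the square in Theorem~\ref{prp:Square} vanishes, so the top map is an equivalence.
\end{proof}

\begin{cor}
\label{prp:Nuclear}
Let $A$ and $B$ be unital, separable, nuclear, $\JS$-stable \ca{s} whose trace simplices are affinely homeomorphic.
Then $R(A)\cong R(B)$.
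The comparison maps of $A$ and $B$ have equivalent fibres, and $A$ and $B$ have isomorphic Hochschild homology, cyclic homology and groups $N^pK_n$.
\end{cor}
\begin{proof}
Both algebras have bounded comparison by Examples~\ref{exa:Comparison}.
Their uniform tracial completions are isomorphic by the classification theorem of \cite{CCE23}.
The result follows from Theorem~\ref{prp:RingIso} and Corollaries~\ref{prp:MayerVietoris} and~\ref{prp:Cyclic}.
\end{proof}

\begin{rmk}
In degree zero, Corollary~\ref{prp:Cyclic} says that $A/[A,A]\cong\Ab/[\Ab,\Ab]$, where $[A,A]$ denotes the linear span of the commutators.
If $A$ has bounded comparison and a unique trace, then $\Ab$ is a finite factor, and by \cite{FH80} this quotient is $\CC$.
So every element of trace zero in $A$ is a finite sum of commutators;
compare \cite{NR16}.

This also shows that some hypothesis is needed in our results.
Robert \cite{Rob15} constructed a simple, unital AH algebra $A$ with a unique trace such that, for every~$m$, some element of trace zero is not a limit of sums of $m$ commutators.
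By Baire's theorem, $[A,A]$ is then properly contained in the kernel of the trace.
Thus $R(A)\to R(\Ab)$ is not an isomorphism for this algebra.
\end{rmk}

%==========================================================================================
\section{Computations}
\label{sec:Computations}

To solve the exact sequence of Corollary~\ref{prp:MayerVietoris}, we need to understand the comparison map for $\Ab$.
In this section we show that traces vanish on its image in the relevant even degrees, and we deduce Corollary~\ref{corB}.

\begin{prp}
\label{prp:VNA}
Every von Neumann algebra $M$ satisfies $K_{-1}(M)=0$ and $K_{-2}(M)=0$.
\end{prp}
\begin{proof}
We use the following fact.
Let $S$ be a unital ring such that the kernel of every module map $S^p\to S^q$ is a direct summand.
Then the finitely presented right $S$-modules form an abelian category, and each of them has projective dimension at most one.
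The bounded derived category of this abelian category is $\Perf(S)$, so $K_{-1}(S)=0$ by \cite[Theorem~6]{Sch06}.

Let $N$ be a von Neumann algebra, let $e\in N$ be a projection, and set $I:=NeN$.
For a rectangular matrix $x$ over $N$, let $s(x)$ denote its right support projection.

\medskip

\textbf{Claim:}
\emph{We have $K_{-1}(N/I)=0$.}
We first check that $x$ has entries in $I$ if and only if $s(x)$ does.
One direction follows from $x=xs(x)$.
If $x$ has entries in~$I$, then $x=ye'z$ for matrices $y,z$ and a finite diagonal matrix $e'=\mathrm{diag}(e,\ldots,e)$.
Then $s(x)\leq s(e'z)=v^*e'v$, where $v$ is the partial isometry in the polar decomposition of $e'z$.
So $s(x)$ has entries in $I$.

Now let $x$ be a $q\times p$ matrix, and let $y\in N^p$ be a column.
The operators $xy$ and $s(x)y$ have the same kernel, and hence the same right support.
Thus $xy$ has entries in $I$ if and only if $s(x)y$ does.
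The kernel of the map $(N/I)^p\to(N/I)^q$ induced by $x$ is therefore the range of the idempotent $1-s(x)$.
The claim follows from the fact above.

\medskip

Taking $N=M$ and $e=0$, we get $K_{-1}(M)=0$.
Next, take $N=M\bar\otimes B(\ell^2)$ and $e=1\otimes e_{11}$.Then $N$ is an infinite sum ring, so all its K-groups vanish \cite{Wag72}.
Proposition~\ref{prp:Localization} now gives $K_{-2}(M)\cong K_{-1}(N/I)=0$.
\end{proof}

In even degrees we identify $K_n^\tp(B)$ with $K_0(B)$ by Bott periodicity.
For $n\geq2$, the next result is classical; see \cite{Kar87}.
We recall the argument.

\begin{prp}
\label{prp:TraceVanishes}
Let $B$ be a unital \ca, let $\tau\in T(B)$, and let $n$ be even with $n\geq2$ or $n=-2$.
Then the composite $\tau_*\circ c_n\colon K_n(B)\to\RR$ is zero.
\end{prp}
\begin{proof}
For $n=-2$, naturality shows that this map factors through $K_{-2}(M_\tau)$, which vanishes by Proposition~\ref{prp:VNA}.

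Let $n=2j\geq2$, and let $GL(B)^\delta$ denote the group $GL(B)$ with the discrete topology.
The degree $n$ part of the Chern character, composed with $\tau_*$, defines a class $\chi\in H^n(BGL(B);\RR)$.
Its value on $\pi_n(BGL(B))=K_n^\tp(B)$ is $\pm\tau_*$.
For a bundle of $B$-modules over a closed oriented $n$-manifold, the corresponding characteristic number is a constant multiple of the integral of $\tau(\Theta^j)$, where $\Theta$ is the curvature of a connection \cite{Sch05}.
It therefore vanishes for flat bundles.

By Thom's theorem, $H_n(BGL(B)^\delta;\QQ)$ is spanned by closed oriented manifolds.
Hence $\chi$ pulls back to zero on $BGL(B)^\delta$, and thus on its plus construction.
Since $c_n$ is induced by the map from this plus construction to $BGL(B)$, the result follows.
\end{proof}

Let $\Aff T(A)$ be the space of continuous affine functions $T(A)\to\RR$, and let $\rho\colon K_0(A)\to\Aff T(A)$ be the pairing with traces.

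\begin{thm}
\label{prp:Formula}
Let $A$ be a unital \ca{} with bounded comparison.
Assume that $K_1^\tp(\Ab)=0$, and that the traces of $A$ induce an isomorphism $K_0(\Ab)\cong\Aff T(A)$.
Then:
\begin{enumerate}
\item
If $n$ is even, with $n\geq2$ or $n=-2$, then $(\iota_*,c_n)$ is an isomorphism
\[
K_n(A)\cong K_n(\Ab)\oplus\ker(\rho).
\]
\item
If $n$ is odd, with $n\geq1$ or $n=-3$, then there is a natural exact sequence
\[
0\to\Aff T(A)/\rho(K_0(A))\to K_n(A)\to K_n(\Ab)\oplus K_1^\tp(A)\to0,
\]
and this sequence splits.
\item
We have $K_{-1}(A)\cong K_{-1}(\Ab)\oplus K_1^\tp(A)$.
\end{enumerate}
The assumptions on $\Ab$ hold if $A$ has finitely many extremal tracial states $\tau$, with each $M_\tau$ infinite-dimensional.
In that case $K_{-1}(A)\cong K_1^\tp(A)$ and $K_{-2}(A)\cong\ker(\rho)$.
\end{thm}
\begin{proof}
Let $m$ be even.
By assumption, $K_m^\tp(\Ab)=\Aff T(A)$ and $K_{m\pm1}^\tp(\Ab)=0$.
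Corollary~\ref{prp:MayerVietoris} therefore gives an exact sequence
\begin{multline*}
0\to K_m(A)\to K_m(\Ab)\oplus K_0(A)\xrightarrow{c_m-\rho}\Aff T(A)\\
\to K_{m-1}(A)\to K_{m-1}(\Ab)\oplus K_1^\tp(A)\to0.
\end{multline*}
If $m\geq2$ or $m=-2$, then $c_m\colon K_m(\Ab)\to\Aff T(A)$ is zero by Proposition~\ref{prp:TraceVanishes}.
This gives~(1) and the exact sequence in~(2).
The latter splits because its first term is divisible.
For $m=0$, the map $c_0$ is an isomorphism, which gives~(3).

In the situation of the last statement, $\Ab$ is a finite direct sum of $\mathrm{II}_1$ factors.
Such an algebra has the required topological K-theory, and its groups $K_{-1}$ and $K_{-2}$ vanish by Proposition~\ref{prp:VNA}.
\end{proof}

\begin{exas}
Each of the following algebras has a unique trace and bounded comparison, and the trace is injective on $K_0$.
Here $\theta$ is irrational, $m\geq2$ and $j\geq1$.
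\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|c|c}
A & K_{2j}(A) & K_{2j-1}(A) & K_{-1}(A)\\ \hline
M_{2^\infty} & K_{2j}(\HF) & K_{2j-1}(\HF)\oplus\RR/\ZZ[\tfrac12] & 0\\
\JS & K_{2j}(\HF) & K_{2j-1}(\HF)\oplus\RR/\ZZ & 0\\
A_\theta & K_{2j}(\HF) & K_{2j-1}(\HF)\oplus\ZZ^2\oplus\RR/(\ZZ+\theta\ZZ) & \ZZ^2\\
C^*_r(\mathbb{F}_m) & K_{2j}(L\mathbb{F}_m) & K_{2j-1}(L\mathbb{F}_m)\oplus\ZZ^m\oplus\RR/\ZZ & \ZZ^m
\end{array}
\]
In all four cases, $K_{-2}(A)=0$.
\end{exas}

\begin{rmks}
(1)
Theorem~\ref{prp:Formula} determines the image of the comparison map in all positive degrees, with no reference to the unknown groups $K_n(\Ab)$.
The map $c_n$ is surjective for odd $n\geq1$, and its image is $\ker(\rho)$ for even $n\geq2$.
The theorem also shows that $K_n(A)\to K_n(\Ab)$ is split surjective for $n\geq1$.
For instance, every higher algebraic K-theory class of $\HF$ comes from the CAR algebra.

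(2)
Rosenberg \cite{Ros97} studied whether \ca{s} are K-regular, and whether their algebraic and topological K-theory agree with finite coefficients in positive degrees.
We do not answer these questions.
By Corollaries~\ref{prp:MayerVietoris} and~\ref{prp:Cyclic}, the obstruction groups for both depend only on $\Ab$ when $A$ has bounded comparison.
For the simple, separable, unital, nuclear, $\JS$-stable algebras with a unique trace, each question is therefore a question about the single ring $\HF$.
It would be of great interest to compute $K_2(\HF)$ and $K_{-3}(\HF)$.
\end{rmks}

%==========================================================================================
\end{document}
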